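\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Susp}{Susp}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem*{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{The Squeezing Problem for Lagrangian Product Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A product torus is a product of $n$ round circles in $\C^n$. We determine, in every dimension, which product tori can be moved into a given ball or a given cube by a Hamiltonian diffeomorphism.
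\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Give $\C^n$ the action-angle coordinates $\rho_i=\pi|z_i|^2$ and $\theta_i=\arg(z_i)/2\pi$, so that the standard symplectic form is
\[ \omega=d\lambda,\qquad \lambda=\sum_{i=1}^n\rho_i\,d\theta_i.\]
We write $B^{2n}(R)=\{\sum\rho_i<R\}$ for the open ball, $P(b_1,\dots,b_n)=\{\rho_i<b_i\text{ for all }i\}$ for the open polydisc, and $D(r)\subset\C$ for the closed disc of area $r$. The \textit{product torus} with areas $a=(a_1,\dots,a_n)$ is
\[ T(a)=\partial D(a_1)\times\dots\times\partial D(a_n).\]
After scaling, we always assume that $\min_i a_i=1$. Let $\Gamma(a)\subset\R$ be the group generated by the numbers $a_i-1$. It consists of the areas of the discs of Maslov index zero. Define $d(a)$ to be the positive generator of $\Gamma(a)$ if this group is infinite cyclic, and put $d(a)=0$ if it is trivial or dense.

\begin{notation}
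For a compact set $K$, the symbol $K\hookrightarrow X$ means that a compactly supported Hamiltonian diffeomorphism of the ambient space maps $K$ into $X$. We write $K\simeq K'$ if such a diffeomorphism maps $K$ onto $K'$.
\end{notation}

Our result is the following.

\begin{theorem}(Main theorem)
Let $n\geq 1$ and $d=d(a)$. Then
\begin{itemize}
\item $T(a)\hookrightarrow B^{2n}(R)$ if and only if $R>n+\min(d,1)$, and
\item $T(a)\hookrightarrow P(b,\dots,b)$ if and only if $b>1+\min(d,1)$.
\end{itemize}
\end{theorem}

We treat the two targets together by considering any product of balls
\[ X=B^{2n_1}(n_1+c_1)\times\dots\times B^{2n_\ell}(n_\ell+c_\ell),\qquad n_1+\dots+n_\ell=n.\]
Call the pair $(X,a)$ \textit{exceptional} if exactly one index $j$ has $c_j>1$, and this index satisfies $n_j=1$ and $c_j\leq d$. This never happens for a ball or a cube, so the main theorem is contained in the next statement.

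\begin{thm}\label{products}
If $T(a)\hookrightarrow X$, then
\begin{equation}\label{cond}
c_j>0\ \text{ for every } j,\qquad\text{and}\qquad c_j>\min(d,1)\ \text{ for some } j.
\end{equation}
Conversely, if (\ref{cond}) holds and $(X,a)$ is not exceptional, then $T(a)\hookrightarrow X$.
\end{thm}

\begin{proof}
We begin with the converse, which comes from two constructions. Let $\epsilon>0$ be small. Permutations of the coordinates are Hamiltonian on compact sets, and we use them freely.

\textbf{Case 1.} Some $c_j$ exceeds $d$.

Proposition \ref{oneLong} gives $T(a)\hookrightarrow D(1+\epsilon)^{n-1}\times D(1+d+\epsilon)$. This polydisc lies in $X$ once its long coordinate is placed in the $j^{th}$ factor.

\textbf{Case 2.} No $c_j$ exceeds $d$.

By (\ref{cond}), we have $1<c_j\leq d$ for some $j$. Propositions \ref{oneLong} and \ref{fold} give
\[ T(a)\hookrightarrow D(1+\epsilon)^{n-2}\times\big(B^4(3+4\epsilon)\cap P(2+3\epsilon,2+3\epsilon)\big).\]
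Since $(X,a)$ is not exceptional, the inequality $c_j>1$ holds either for a factor with $n_j\geq2$ or for two factors with $n_j=1$. We place the last two coordinates there.

It remains to show that (\ref{cond}) is necessary. The first condition is lemma \ref{positive}, and it implies the second when $d=0$. The case $d>0$ is theorem \ref{remaining}.
\end{proof}

The main theorem also shows that certain inclusions of polydiscs are optimal.

\begin{cor}
Let $1\leq x\leq 2$. The polydisc $D(1)^{n-1}\times D(x)$ embeds symplectically into $B^{2n}(R)$ if and only if $R>n-1+x$.
\end{cor}

Indeed, an embedding of a compact convex set extends to a Hamiltonian diffeomorphism, and this polydisc contains $T(1,\dots,1,x)$, for which $d=x-1$.

The squeezing problem was solved in dimension four by Hind and Opshtein. In our notation their result reads as follows.

\begin{thm}\label{HO}(Hind--Opshtein, \cite{HO})
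Let $x\geq1$. Then $T(1,x)\hookrightarrow B^4(R)$ if and only if $R>\min(1+x,3)$. For $b_1\leq b_2$, we have $T(1,x)\hookrightarrow P(b_1,b_2)$ if and only if either $b_1>2$, or $b_1>1$ and $b_2>x$.
\end{thm}

Other four-dimensional targets are treated in \cite{HZ,HKshape}. For $n\geq3$, the obstruction that we know from the literature is the Lagrangian capacity, computed for the ball by Cieliebak and Mohnke \cite{CM} and for convex toric domains by Faisal and Li \cite{FL}. It never gives more than $R\geq n$.

By the main theorem, the \textit{squeezing function} of the ball is
\[ \inf\{R \mid T(a)\hookrightarrow B^{2n}(R)\}=n+\min(d(a),1).\]
It has two features that are absent in dimension four. First, it is discontinuous: it takes the value $3+1/q$ at $T(1,2,2+1/q)$, for $q$ a positive integer, and the value $4$ at $T(1,2,2)$. Second, even for small $d$ it can be smaller than the value given by any equivalent product torus. For example, $T(1,1+d,1+d)$ fits into $B^6(3+d+\epsilon)$, although by Chekanov's classification no equivalent product torus lies in $B^6(3+2d)$.

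The obstruction is built on the idea behind Irvine's solution of the stabilized embedding problem for polydiscs \cite[\S5]{Irvine}; see also \cite{HO}. There, a curve of very high degree is broken into planes along a Lagrangian torus. Subtracting half the index of a plane from its area shows that the plane can wind in only one sense around the long direction of the torus. The winding numbers add up to zero, so they all vanish. We use the same comparison, in all degrees at once.

Two further steps are needed in higher dimensions. Discs of non-positive Maslov index cannot be avoided, so we replace the broken curves by an algebraic count. This step uses Fukaya's cyclic $A_\infty$ algebra \cite{Fukaya}, and through it the theory of Kuranishi structures. Also, the vanishing of one winding number still leaves $n-1$ directions, and area no longer produces a contradiction. We obtain one from the local monodromy theorem.

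The paper is arranged as follows. Sections \ref{susp} and \ref{folding} contain the two constructions. In section \ref{count} we state an existence theorem for a Laurent polynomial that counts discs. In section \ref{wind} we examine the winding numbers of these discs, and in section \ref{lead} we reach the contradiction. The existence theorem is proved in section \ref{bigproof}, which can be read directly after section \ref{count}. Section \ref{except} discusses the exceptional pairs.

The following symbols keep their meaning throughout.
\begin{itemize}
\item $n$ is the dimension of the torus, and $d=d(a)$.
\item $\ell$ is the number of factors of $X$, and $R_j=n_j+c_j$ are their capacities.
\item $I_j\subset\{1,\dots,n\}$ is the set of coordinates of the $j^{th}$ factor.
\item $\nu(e)=\sum_j(n_j+1)e_j$ for a vector $e=(e_1,\dots,e_\ell)$.
\item $\N$ includes $0$.
\end{itemize}

\section{The Suspension of a Torus}\label{susp}
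In this section we move a product torus into a polydisc with only one long side. We start from Chekanov's classification.

\begin{thm}\label{chek}(Chekanov, \cite{Chekanov}; see also \cite{CS})
We have $T(a)\simeq T(a')$ if and only if $a$ and $a'$ have the same smallest entry, this entry occurs equally often in both, and $\Gamma(a)=\Gamma(a')$.
\end{thm}

The suspension and the twist used below are also variants of constructions in \cite{Chekanov}. Give $T^*S^1$ coordinates $(\theta,p)\in\R/\Z\times\R$ and the form $dp\wedge d\theta$, and let $O_p$ be the circle at height $p$. On the subset $\{p+\pi|\zeta|^2>0\}$ of $\C\times T^*S^1$, define
\begin{equation}\label{Xi}
\Xi(\zeta,\theta,p)=\Big(e^{-2\pi i\theta}\zeta,\ \sqrt{|\zeta|^2+p/\pi}\;e^{2\pi i\theta}\Big)\in\C^2.
\end{equation}
This is an embedding, and $\Xi^*\lambda=\lambda+p\,d\theta$.

\begin{definition}
Let $K\subset\C^k\times T^*S^1$ be compact. Translate the first complex coordinate $\zeta$ by a large positive number, and then apply $\Xi$ to $(\zeta,\theta,p)$. The resulting subset of $\C^{k+1}$ is the \emph{suspension} $\Susp(K)$.
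\end{definition}

The trace of an isotopy of $K$ is compact, so a large translation moves it into the domain of $\Xi$. Hence $\Susp(K)$ is well defined up to $\simeq$, and suspension respects the relations $\simeq$ and $\hookrightarrow$ between compact sets.

\begin{lemma}\label{three}
Let $K\subset\C^{k-1}$ be compact, and let $d,r,\epsilon>0$. Then
\begin{enumerate}
\item $\Susp(\partial D(1)\times K\times O_d)\simeq\partial D(1)\times K\times\partial D(1+d)$;
\item $\Susp(D(r)\times K\times O_0)\hookrightarrow D(r+\epsilon)\times K\times D(r+\epsilon)$;
\item $T(1,1+d)\times O_0\simeq T(1,1+d)\times O_d$ in $\C^2\times T^*S^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
At height $p=d$ the map $\Xi$ is defined for all $\zeta$. We may therefore undo the translation, and (1) follows from (\ref{Xi}).

At height $p=0$ the map $\Xi$ is defined for $\zeta\neq0$, and both of its components have modulus $|\zeta|$. A Hamiltonian isotopy of $\C\setminus\{0\}$ carries the translated disc into $\{0<\pi|\zeta|^2<r+\epsilon\}$. This gives (2).

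For (3), choose loops $B_u\colon\R/\Z\to SU(2)$, $u\in[0,1]$, with $B_0$ equal to the identity and $B_1(\theta)=\mathrm{diag}(e^{2\pi i\theta},e^{-2\pi i\theta})$. Let $H_u(z,\theta)$ be the value of $\lambda$ on the velocity of $\theta\mapsto B_u(\theta)z$. The diffeomorphisms
\[ (z,\theta,p)\mapsto\big(B_u(\theta)z,\ \theta,\ p-H_u(z,\theta)\big)\]
preserve $\lambda+p\,d\theta$, so they form a Hamiltonian isotopy. On $T(1,1+d)$ we have $H_1=\rho_1-\rho_2=-d$.
\end{proof}

\begin{prop}\label{oneLong}
Let $\epsilon>0$. If $d=0$, then $T(a)\hookrightarrow D(1+\epsilon)^n$. If $d>0$, then
\[ T(a)\hookrightarrow D(1+\epsilon)^{n-1}\times\partial D(1+d).\]
\end{prop}
\begin{proof}
There is nothing to prove if $\Gamma(a)=0$. Suppose that $\Gamma(a)$ is dense, so that it is free of rank at least two. The Euclidean algorithm replaces two elements of a basis by elements of $(0,\epsilon)$, and the others can then be reduced modulo one of these. Repeating basis elements if necessary, theorem \ref{chek} gives an equivalent product torus inside $D(1+\epsilon)^n$.

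Now let $d>0$, and put $T_q=\partial D(1)\times\partial D(1+d)^q$. By theorem \ref{chek}, we have $T(a)\simeq\partial D(1)^{n-q-1}\times T_q$ for some $q\geq1$. It suffices to prove that $T_q\hookrightarrow D(1+\epsilon)^q\times\partial D(1+d)$ for all $\epsilon$. This is clear for $q=1$. Parts (1) and (3) of lemma \ref{three} and induction give
\[ T_{q+1}\simeq\Susp(T_q\times O_d)\simeq\Susp(T_q\times O_0)\hookrightarrow\Susp\big(D(1+\epsilon/2)^q\times\partial D(1+d)\times O_0\big).\]
Part (2) completes the step.
\end{proof}

\section{Folding a Solid Torus}\label{folding}
The torus produced by proposition \ref{oneLong} need not be a product, so theorem \ref{HO} cannot be applied to two of its factors. We need the following version for a solid torus.

\begin{prop}\label{fold}
If $0<r<x$ and $\epsilon>0$, then
\[ D(r)\times\partial D(x)\hookrightarrow B^4(3r+\epsilon)\cap P(2r+\epsilon,2r+\epsilon).\]
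\end{prop}

We shall place a solid torus in the target by the bridge construction of Guth \cite{Guth} and Hind--Kerman \cite{HK}, and then identify its Hamiltonian isotopy class by rescaling. Recall that a path of embeddings $j_u$ of a compact manifold into $\C^n$ extends to a Hamiltonian isotopy whenever the forms $j_u^*\lambda-j_0^*\lambda$ are exact.

\begin{definition}
A \emph{chart} is a symplectic embedding $\psi$ into $\C^2$ of a neighborhood of the circle $\{0\}\times O_0\subset\C\times T^*S^1$. Its \emph{action} is the integral of $\psi^*\lambda$ over this circle. Its \emph{degree} is the class in $\pi_1(Sp(4))=\Z$ of the loop $d\psi$ along the circle.
\end{definition}

\begin{lemma}\label{germ}
If two charts $\psi_0,\psi_1$ have action zero and the same degree, then $\psi_0(K)\simeq\psi_1(K)$ for all compact sets $K$ sufficiently close to the circle.
\end{lemma}
\begin{proof}
Join the two core loops by a path of embedded loops in $\C^2$ that is constant near its ends, and let $\alpha(u)$ be their actions. Choose a family of Darboux balls, each meeting the corresponding loop in a real segment $\{(s,0)\}$. For $N$ large, replace the segment by the graph
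\[ \Big(s,\ N^{-1/2}\big(h_+(u)\chi_+(s)e^{iNs}+h_-(u)\chi_-(s)e^{-iNs}\big)\Big),\]
where $\chi_\pm$ are real bump functions with disjoint supports and $\int\chi_\pm^2=2$. This adds $h_+^2-h_-^2$ to the action. Take $h_\pm=(\kappa\mp\alpha)/2$, where $\kappa$ equals $1$ on the support of $\alpha$ and vanishes at the ends. Then all loops in the path have action zero.

By the isotropic neighborhood theorem with parameters, the germ of a chart with a given core is determined up to isotopy by its framing of the symplectic normal bundle. Homotopy classes of framings are distinguished by the degree. So our path of loops extends to a path of charts from $\psi_0$ to $\psi_1$ on a common tubular neighborhood. These charts have action zero, and hence the path extends to a Hamiltonian isotopy.
\end{proof}

\begin{proof}[Proof of proposition \ref{fold}]
For $0<\sigma\leq1$, put $K_\sigma=D(\sigma^2r)\times O_{\sigma^2x}$.

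\textbf{Step 1.} \textit{The standard solid torus.} For $h\geq0$ let
\[ \Xi_h(z,\theta,p)=\Xi\big(h+e^{2\pi i\theta}z,\ \theta,\ p-\pi|z|^2\big).\]
The form $\Xi_h^*\lambda-\lambda-p\,d\theta$ is exact. Since $x>r$, each $\Xi_h$ is defined on $K_1$, and $\Xi_0(K_1)=D(r)\times\partial D(x)$. The map $\psi_0=\Xi_1$ is a chart of action zero. Its degree is $1$, as one sees by moving $O_0$ to $O_x$ and then $h$ to $0$. By the homogeneity of (\ref{Xi}),
\begin{equation}\label{stdtube}
\sigma^{-1}\psi_0(K_\sigma)=\Xi_{1/\sigma}(K_1)\simeq D(r)\times\partial D(x).
\end{equation}

\textbf{Step 2.} \textit{The bridge.} Fix a small $\delta>0$ and put $r'=r+\delta$. Use the coordinates $(\rho_1,\theta_1)\in(0,\infty)\times(0,1)$ on the first plane, slit along a ray, and Cartesian coordinates $(s,y)$ on the second. Choose a symplectic embedding $\iota\colon D(r)\to(0,r')\times(0,1)$. Let $f\colon\R\to[0,r']$ be smooth and even, supported in $(-1,1)$, equal to $r'$ near $0$, and non-increasing for $s\geq0$. The map
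\[ \Phi(\rho_1,\theta_1,s,y)=\big(\rho_1+f(s),\ \theta_1,\ s,\ y-f'(s)\theta_1\big)\]
is a symplectic embedding. It changes the primitive $\rho_1d\theta_1-y\,ds$ by $d(f\theta_1)$.

Let $Y$ be the set of points $(s,y)$ with $|s|\leq1$ and $y$ between $0$ and $-f'(s)$. The part of $Y$ on which $f\geq h$ has area $2(r'-h)$. Choose a closed disc $\Delta$ of area less than $2r'+\delta$ that contains $Y$ in its interior, is symmetric about the origin, and meets each axis in a chord. Form a surface $F$ from a thin annulus around $\partial\Delta$ and two thin bands along the chords. It is immersed in the plane, with a single overlap at the origin. Define
\[ \Psi\colon D(r)\times F\to\C^2\]
to be $\Phi\circ(\iota\times\mathrm{id})$ on the horizontal band, and $\iota\times\mathrm{id}$ elsewhere. Over the overlap, the two sheets have $\rho_1>r'$ and $\rho_1<r'$ respectively. So $\Psi$ is a symplectic embedding if $F$ is thin enough.

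We estimate its image. Choose levels $0=h_0<\dots<h_m=r'$ with gaps at most $\delta$, and regard $f$ as zero away from the horizontal band. For thin $F$, the part of the image on which $f\geq h_i$ projects into a disc of area less than $2(r'-h_i)+\delta$ in the second plane, and these discs can be taken nested. A Hamiltonian diffeomorphism of that plane makes them all round and centered at $0$. A point with $h_i\leq f\leq h_{i+1}$ then satisfies
\[ \rho_1<r'+h_{i+1},\qquad \rho_2<2(r'-h_i)+\delta.\]
For small $\delta$ it follows that
\begin{equation}\label{size}
\Psi(D(r)\times F)\hookrightarrow B^4(3r+\epsilon)\cap P(2r+\epsilon,2r+\epsilon).
\end{equation}

\textbf{Step 3.} \textit{A long loop in $F$.} An embedded loop in $F$ has a neighborhood symplectomorphic to a neighborhood of $O_0$, so it determines a chart through $\Psi$. The action of this chart is the signed area of the loop in the plane, because $f\theta_1$ vanishes at the ends of the band. Its degree is the rotation number of the loop, as one sees by scaling $f$ to zero.

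Consider the loop that follows the horizontal chord from left to right, then $\partial\Delta$ through the first quadrant, then the vertical chord downwards, and then $\partial\Delta$ through the third quadrant. It is embedded in $F$. In the plane it is a symmetric figure eight, so its signed area and its rotation number are zero. The boundary of the upper half of $\Delta$ has rotation number $1$, and after a small isotopy it crosses the figure eight exactly once in $F$.

Apply to this second loop an $N$-fold Dehn twist, centered on the parallel copy of the figure eight that has signed area $\eta$. The result is embedded in $F$, its rotation number is still $1$, and its signed area has changed by $N\eta$. Here $\eta$ may vary in an interval around $0$ that does not depend on $N$. For $N$ large we thus obtain a smooth family of embedded loops $\beta_v\subset F$, $v\in[0,x]$, with rotation number $1$ and signed area $v$.

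Let $\psi_1$ be the chart determined by $\beta_0$. It has action zero and degree $1$. The embeddings
\[ D(r)\times S^1\to\C^2,\qquad (z,\theta)\mapsto\sigma^{-1}\Psi\big(\sigma z,\beta_{\sigma^2x}(\theta)\big),\qquad 0<\sigma\leq1,\]
all pull $\omega$ back to the area form of $D(r)$, and their cores all have action $x$. So they are Hamiltonian isotopic. For small $v$, the loop $\beta_v$ is a graph over $O_0$ of mean height $v$, and it can be straightened to $O_v$ without changing its signed area. For small $\sigma$, lemma \ref{germ} and (\ref{stdtube}) now give
\[ \Psi(D(r)\times\beta_x)\simeq\sigma^{-1}\psi_1(K_\sigma)\simeq\sigma^{-1}\psi_0(K_\sigma)\simeq D(r)\times\partial D(x).\]
Together with (\ref{size}), this proves the proposition.
\end{proof}

\section{Counting Discs}\label{count}
We turn to the obstruction. From now on $\varphi$ is a compactly supported Hamiltonian diffeomorphism of $\C^n$ with
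\[ L:=\varphi(T(a))\subset X.\]
Compactify $X$ to
\[ M=\CP^{n_1}(R_1)\times\dots\times\CP^{n_\ell}(R_\ell),\]
where the lines of the $j^{th}$ factor have area $R_j$. Let $J$ be the standard complex structure, and let $H_\infty=M\setminus X$ be the union of the $\ell$ divisors at infinity.

We use $\varphi$ to identify $H_2(X,L)=H_1(L)$ with $\Z^n$. A class in $H_2(M,L)$ is then a pair $(\gamma,e)\in\Z^n\times\Z^\ell$, where $\gamma$ is its boundary and $e$ lists its intersection numbers with the divisors. Its area and its Maslov index are
\begin{equation}\label{areaindex}
\A(\gamma,e)=a\cdot\gamma+\sum_jR_je_j,\qquad \mu(\gamma,e)=2\sum_i\gamma_i+2\nu(e).
\end{equation}
Let $G\subset H_2(M,L)$ be the monoid generated by the classes of $J$-holomorphic spheres and of $J$-holomorphic discs with boundary on $L$. Every nonzero element of $G$ has $e\in\N^\ell$ and $\A>0$. By Gromov compactness, only finitely many elements of $G$ have area below any given bound.

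We record the class $(\gamma,e)$ by the monomial $z^\gamma t^e$, and we write $\ct$ for the constant term with respect to the variables $z$. The polynomial
\[ W_{std}=\sum_{i=1}^nz_i+\sum_{j=1}^\ell t_j\prod_{i\in I_j}z_i^{-1}\]
counts the discs of Maslov index $2$ on a toric fiber. By the multinomial theorem,
\begin{equation}\label{period}
\ct(W_{std}^N)=\sum_{e\in\N^\ell,\ \nu(e)=N}\alpha(e)\,t^e,\qquad\text{where}\qquad\alpha(e)=\frac{\nu(e)!}{\prod_j(e_j!)^{n_j+1}}.
\end{equation}

Here is the existence theorem on which the obstruction rests.

\begin{thm}\label{potential}
For every $N_0$ there is a polynomial $W\in\R[z_1^{\pm1},\dots,z_n^{\pm1},t_1,\dots,t_\ell]$ with the following properties.
\begin{enumerate}
\item If $z^\gamma t^e$ occurs in $W$, then $(\gamma,e)\in G$ and $\mu(\gamma,e)=2$.
\item If $z^\gamma t^0$ occurs in $W$, then $a\cdot\gamma\geq1$.
\item $\ct(W^N)=\ct(W_{std}^N)$ for all $N\leq N_0$.
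\end{enumerate}
\end{thm}

Property (3) takes the place of a neck-stretching argument. It expresses a sphere class with Chern number $N$ as a sum of $N$ disc classes of Maslov index $2$, and it also counts the ways of doing so. For monotone tori, an identity of this kind was proved by Tonkonog \cite{Tonkonog}. The proof of theorem \ref{potential} is independent of its application, and we postpone it to section \ref{bigproof}.

\section{Analysis of the Winding Numbers}\label{wind}
We first see what the lines of $M$ have to say.

\begin{lemma}\label{positive}
We have $c_j>0$ for every $j$.
\end{lemma}
\begin{proof}
Take $N_0\geq n_j+1$. The monomial $t_j$ occurs in $\ct(W^{n_j+1})$, so it is a product of $n_j+1$ monomials of $W$. Exactly $n_j$ of these have $e=0$, and each of them has area at least $1$. The remaining one has positive area. The areas add up to $R_j$, so $R_j>n_j$.
\end{proof}

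For the rest of this section we assume, in order to reach a contradiction, that
\begin{equation}\label{bad}
d>0\qquad\text{and}\qquad c_j\leq c:=\min(d,1)\ \text{ for all } j.
\end{equation}
Define the \textit{winding number} of a class by
\[ k(\gamma)=\frac1d\sum_i(a_i-1)\gamma_i.\]
By the definition of $d$, this is a surjective homomorphism $\Z^n\to\Z$. The next lemma is our version of the comparison in \cite[\S5]{Irvine}.

\begin{lemma}\label{sign}
Every monomial $z^\gamma t^e$ of $W$ has $k(\gamma)\geq0$. If $k(\gamma)=0$, then $\A(\gamma,e)\leq1$.
\end{lemma}
\begin{proof}
Subtract half of the index from the area in (\ref{areaindex}). Since $\mu=2$, we get
\begin{equation}\label{mainin}
\A(\gamma,e)-1=d\,k(\gamma)+\sum_j(c_j-1)e_j.
\end{equation}
Every term of the last sum is non-positive, which proves the second claim. If $e=0$, then $\A\geq1$ by property (2), so $k(\gamma)\geq0$. If $e\neq0$, then the sum is at most $c-1$, and so
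\[ 0<\A(\gamma,e)\leq d\,k(\gamma)+c\leq d\,(k(\gamma)+1).\]
As $k(\gamma)$ is an integer, it is non-negative.
\end{proof}

\begin{thm}\label{fewer}
Assume (\ref{bad}). Then there is a polynomial $f\in\R[x_1^{\pm1},\dots,x_{n-1}^{\pm1},t_1,\dots,t_\ell]$ such that $\ct(f^N)=\ct(W_{std}^N)$ for all $N$.
\end{thm}
\begin{proof}
If a product of monomials of $W$ contributes to a constant term, then their winding numbers add up to zero. By lemma \ref{sign} they all vanish. So the part of $W$ with winding number zero still has property (3). Choosing a basis of $\ker k\cong\Z^{n-1}$, we regard this part as a Laurent polynomial in $x_1,\dots,x_{n-1}$.

It remains to remove the dependence on $N_0$. By lemma \ref{sign}, the polynomial just constructed lies in the span of the monomials of $G$ with $k=0$ and $\A\leq1$. This space is finite-dimensional and does not depend on $N_0$. Inside it, the equations $\ct(f^N)=\ct(W_{std}^N)$ for $N\leq N_0$ cut out a decreasing sequence of nonempty real algebraic sets. The sequence stabilizes by Hilbert's basis theorem, and we take $f$ in the intersection.
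\end{proof}

We call $f$ the \textit{leading polynomial}.

\section{Analysis of the Leading Polynomial}\label{lead}
In this section we show that $n-1$ variables are too few, which finishes the proof of the main theorem. The use of local monodromy to bound a number of variables is taken from the work of Harder and Kramer-Miller on diagonals of rational functions \cite{HKM}. It rests on the following result.

\begin{thm}\label{katz}(Deligne; see \cite[Theorem 14.3]{Katz})
Let $Z$ be a smooth affine variety over $\C(u)$. The Gauss--Manin connection on $H^i_{dR}(Z)$ has regular singularities, and the Jordan blocks of its local monodromies have size at most $i+1$.
\end{thm}

\begin{prop}\label{variables}
Suppose that $f\in\C[x_1^{\pm1},\dots,x_r^{\pm1},t_1,\dots,t_\ell]$ satisfies $\ct(f^N)=\ct(W_{std}^N)$ for all $N$. Then $r\geq n$.
\end{prop}
\begin{proof}
Let $\Bbbk\subset\C$ be the field generated by the coefficients of $f$. Choose $\tau_1,\dots,\tau_\ell\in\C$ algebraically independent over $\Bbbk$, and put $g(x)=f(x,\tau)$. By (\ref{period}), $g$ is nonzero and has constant term zero, so it is not constant. Substituting $t_j=\tau_ju^{n_j+1}$, we have
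\[ \varpi(u):=\sum_N\ct(g^N)u^N=\sum_{e\in\N^\ell}\alpha(e)\,t^e.\]
Write $\vartheta=u\,d/du$, so that $\vartheta t^e=\nu(e)t^e$.

\textbf{Step 1.} \textit{An operator with few logarithms.} Let $\mathbb{T}$ be the $r$-dimensional algebraic torus over $\Bbbk(\tau,u)$. The hypersurface $Z=\{ug=1\}$ is the generic fiber of $g$, so it is smooth. The residue sequence
\[ H^r_{dR}(\mathbb{T})\to H^r_{dR}(\mathbb{T}\setminus Z)\to H^{r-1}_{dR}(Z)\]
is exact and respects the Gauss--Manin connections. Its first term is spanned by $dx/x=\bigwedge_i dx_i/x_i$. Let $Q$ be a nonzero operator in $\vartheta$, of minimal order, that annihilates the residue of $(1-ug)^{-1}dx/x$. Then $Q$ sends the class of this form to a multiple of $dx/x$. For small $u$, the integral of the form over $\{|x_i|=1\}$ is $(2\pi i)^r\varpi(u)$. Hence $Q\varpi\in\Bbbk(\tau,u)$. Clearing denominators, we may assume that both $Q\varpi$ and the coefficients of $Q$ lie in $\Bbbk[\tau,u]$.

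The differential module defined by $Q$ is a submodule of $H^{r-1}_{dR}(Z)$. By theorem \ref{katz}, every solution of $Q$ in $\C[[u]][\log u]$ converges and has degree at most $r-1$ in $\log u$.

\textbf{Step 2.} \textit{A solution with many logarithms.} Write $Q$ as a finite sum
\[ Q=\sum_{l\in\Z}u^lQ_l,\qquad Q_l=\sum_{m\in\N^\ell}t^mq_{l,m}(\vartheta),\qquad q_{l,m}\in\Bbbk[\vartheta].\]
The monomials $u^lt^e$ are linearly independent over $\Bbbk$, so each $Q_l\varpi$ is a polynomial in $t$. Extend $\alpha$ to a meromorphic function on $\C^\ell$ using the Gamma function, and put
\[ F_l(e)=\sum_mq_{l,m}(\nu(e-m))\,\alpha(e-m).\]
At a lattice point $e$ with all coordinates large, $F_l(e)$ is the coefficient of $t^e$ in $Q_l\varpi$, which is zero. Since $F_l/\alpha$ is a rational function, $F_l$ vanishes identically.

For $e\in\Z^\ell$, consider $b_e(\xi)=\nu(\xi)\,\alpha(e+\xi)$ near $\xi=0\in\C^\ell$. The numerator of $\alpha(e+\xi)$ has at most a simple pole along $\nu(\xi)=0$, so $b_e$ is holomorphic. If $e_j<0$, then $b_e$ is divisible by $\xi_j^{n_j+1}$. Thus in the ring
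\[ \mathcal{R}=\C[[\xi_1,\dots,\xi_\ell]]/(\xi_1^{n_1+1},\dots,\xi_\ell^{n_\ell+1})\]
we have $b_e=0$ unless $e\in\N^\ell$. Define
\[ \Pi=u^{\nu(\xi)}\sum_{e\in\N^\ell}b_e(\xi)\,t^e\ \in\ \mathcal{R}[[u]][\log u].\]
The coefficient of $u^{\nu(\xi)}t^e$ in $Q_l\Pi$ is $\nu(\xi)F_l(e+\xi)=0$. Therefore $Q\Pi=0$.

In $\mathcal{R}$, the element $\nu(\xi)^n$ is a nonzero multiple of $\prod_j\xi_j^{n_j}$. Since $\alpha(0)=1$, the coefficient of $u^0(\log u)^{n-1}$ in $\Pi$ is $\nu(\xi)^n/(n-1)!$. So the coefficient of $\prod_j\xi_j^{n_j}$ in $\Pi$ is a solution of $Q$ of degree at least $n-1$ in $\log u$. Step 1 gives $n-1\leq r-1$.
\end{proof}

\begin{thm}\label{remaining}(Main theorem, remaining case)
If $d>0$ and $T(a)\hookrightarrow X$, then $c_j>\min(d,1)$ for some $j$.
\end{thm}
\begin{proof}
Otherwise (\ref{bad}) holds. Theorem \ref{fewer} then produces a polynomial in $r=n-1$ variables, which proposition \ref{variables} forbids.
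\end{proof}

\section{The Proof of Theorem \ref{potential}}\label{bigproof}
This section uses the definitions of section \ref{count}, and nothing from sections \ref{wind} or \ref{lead}. The plan is as follows.
\begin{itemize}
\item We enlarge the symplectic form until $L$ is Hamiltonian isotopic to a toric fiber inside $M$.
\item We encode the discs on $L$ by Fukaya's cyclic $A_\infty$ algebra.
\item We convert this algebra into a divergence-free polyvector field, whose function part is $W$. A change of almost-complex structure then changes $W$ by a volume-preserving substitution.
\end{itemize}
Formality was applied to exterior algebras in Floer theory by Seidel \cite{Seidel}. The role of polyvector fields in recording discs of negative Maslov index was pointed out by Auroux \cite{Auroux}.

\begin{prop}\label{enlarge}
There is a K\"ahler form $\omega'$ on $(M,J)$, equal to $\omega$ near $L$, and a path $J_u$ of $\omega'$-compatible almost-complex structures with $J_1=J$, such that the following hold.
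\begin{enumerate}
\item The class $(\gamma,0)$ has $\omega'$-area $a\cdot\gamma$.
\item Every $J_u$-holomorphic disc or sphere has $e\in\N^\ell$.
\item The classes of $J_0$-holomorphic discs and spheres are sums of the $n+\ell$ classes occurring in $W_{std}$. In each of these $n+\ell$ classes the discs are regular, and exactly one passes through each point of $L$.
\end{enumerate}
\end{prop}
\begin{proof}
On the affine chart of $\CP^{n_j}$, choose a smooth radial plurisubharmonic function that is constant on a ball containing the projection of $L$ and equals $\log|w|$ near infinity. A multiple of its Levi form extends to a semipositive form $\eta_j$ in the hyperplane class. Put $\omega'=\omega+S\sum_j\eta_j$. Radial maps identify $(M\setminus H_\infty,\omega')$ with $\prod_jB^{2n_j}(R_j+S)$, and on a product of balls containing $L$ this agrees with the old identification. This gives (1).

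For $S$ large, $\varphi$ is a Hamiltonian diffeomorphism of $(M,\omega')$ supported away from $H_\infty$, and $T(a)$ is a toric fiber. Put $J_0=\varphi_*J$, and choose the path $J_u$ equal to $J$ near $H_\infty$. A curve that is not contained in $H_\infty$ meets each divisor non-negatively, and a curve contained in $H_\infty$ is holomorphic for the product structure. This gives (2). Part (3) is the classification of discs on a toric fiber by Cho and Oh \cite{ChoOh}.
\end{proof}

Let $G_0$ be the monoid generated by the classes of $J_0$-holomorphic discs and spheres, and let $\widehat G$ be generated by the corresponding classes for all $J_u$. Then $G_0$ and $G$ lie in $\widehat G$, and $\widehat G$ has finitely many elements below each $\omega'$-area.

\subsection{Cyclic cochains}
Put $V=H^1(L;\R)$ and $A=H^*(L;\R)=\Lambda V$, and regard $\gamma\in\Z^n$ as a linear form on $V$. A Hochschild cochain is a sequence of maps $\psi_k\colon A[1]^{\otimes k}\to A[1]$, $k\geq0$. Cochains form a differential graded Lie algebra under the Gerstenhaber bracket, the differential being the bracket with the product of $A$.

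\begin{definition}
Let $\g_\gamma$ be the complex of cochains with the following three properties. They vanish when an input equals $1$. The Poincar\'e pairing $\langle\psi_k(v_1,\dots,v_k),v_0\rangle$ is cyclically symmetric, with the usual signs. Finally, they satisfy the \emph{divisor equation}
\begin{equation}\label{divisor}
\sum_{i=0}^k\psi_{k+1}(v_1,\dots,v_i,b,v_{i+1},\dots,v_k)=\gamma(b)\,\psi_k(v_1,\dots,v_k)\qquad\text{for all } b\in V.
\end{equation}
\end{definition}

The left side of (\ref{divisor}) is the bracket of $\psi$ with the cocycle $b$, which has degree zero. Hence $[\g_\gamma,\g_{\gamma'}]\subset\g_{\gamma+\gamma'}$. Fix an energy bound $E$. For a submonoid $K\subset\widehat G$, put
\[ \g(K)=\bigoplus_{\beta=(\gamma,e)\in K,\ \ 0<\omega'(\beta)<E}\g_\gamma\,q^\beta,\qquad \deg q^\beta=\mu(\beta).\]
Discarding terms of area at least $E$ makes this a nilpotent differential graded Lie algebra. The next theorem is the only input from Floer theory.

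\begin{thm}\label{fukaya}(Fukaya, \cite[\S\S7, 10, 11, 13]{Fukaya})
The stable $J_0$-holomorphic discs and the stable $J$-holomorphic discs define Maurer--Cartan elements $\mathfrak{m}^0\in\g(G_0)$ and $\mathfrak{m}^1\in\g(G)$, and these are gauge equivalent in $\g(\widehat G)$. If $\beta$ is indecomposable in $G_0$, has Maslov index $2$, and has regular discs, then the component of $\mathfrak{m}^0_\beta$ with no inputs is the signed number of these discs through a point of $L$.
\end{thm}

We explain how this matches the reference. Fukaya constructs a cyclic unital filtered $A_\infty$ algebra modulo energy $E$, and a path $J_u$ gives a cyclic unital pseudo-isotopy between two such algebras. Both are transferred to harmonic forms. We use a flat metric, so the part of energy zero is the exterior algebra $A$ with no higher products. The $A_\infty$ relations are then the Maurer--Cartan equation, and the differential equation of a pseudo-isotopy integrates to a gauge equivalence. The perturbed moduli spaces, including the parametrized ones, are compatible with forgetting boundary marked points. This gives (\ref{divisor}) for the operations of the algebra and of the pseudo-isotopy; for the latter, see also \cite{Tu,Yuan}. No assumption on the Maslov indices of discs is made.

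\subsection{Polyvector fields}
The polyvector fields of the graded algebra $A$ form the space $\widehat{\Sym}(V^*)\otimes\Lambda V$. This is also the space of formal polyvector fields on $V$, and up to signs the two readings give the same Schouten bracket and the same divergence. Identify $z^\gamma$ with the function $\exp(\gamma)$ on $V$, so that a vector $b\in V$ acts by $b\cdot z^\gamma=\gamma(b)z^\gamma$. The divergence-free fields of weight $\gamma$ form the space
\[ \h_\gamma=\{z^\gamma v\mid v\in\Lambda V,\ \iota_\gamma v=0\}.\]
A $p$-vector has degree $p-1$, the differential is zero, and $[\h_\gamma,\h_{\gamma'}]\subset\h_{\gamma+\gamma'}$. Define $\h(K)$ in the same way as $\g(K)$.

\begin{prop}\label{formal}
Kontsevich's formula defines an $L_\infty$ morphism $U=(U_l)_{l\geq1}$ with
\[ U_l(\h_{\gamma_1},\dots,\h_{\gamma_l})\subset\g_{\gamma_1+\dots+\gamma_l}.\]
Its linear term is the Hochschild--Kostant--Rosenberg map.
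\end{prop}
\begin{proof}
Kontsevich \cite{Kontsevich} constructs an $L_\infty$ morphism from polyvector fields on $\R^m$ to Hochschild cochains, as a sum over graphs without tadpoles. The weight of a graph is the integral, over a configuration space of its vertices, of a product of one-forms indexed by its edges. Felder and Shoikhet proved that the value of this morphism on divergence-free fields is cyclic; see \cite{FS} and \cite[\S5]{WC}.

Both statements are identities among the weights of graphs. Indeed, integration by parts expresses the cyclic rotation of a graph operator as a universal sum of graph operators, and a graph with a tadpole vanishes on divergence-free inputs. Graphs without tadpoles are linearly independent on such inputs when $m$ is large. To see this, assign a coordinate $x_i$ to each edge of a given graph, place $\partial/\partial x_i$ at its source and $x_i$ at its target, and evaluate at the origin. It follows that the same identities hold for the graded algebra $A$, whose integral is the Poincar\'e trace. Only finitely many graphs contribute for each $l$ and each number of inputs, so formal coefficients are allowed.

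If no edge ends at some input vertex, then the integrand does not involve the position of this vertex, and the weight is zero. So the values of $U$ vanish when an input equals $1$.

Finally, $U_l(b,\cdot,\dots,\cdot)=0$ for $b\in V$ and $l\geq2$. For $b$ is a linear function, so its vertex has no outgoing edge and at most one incoming edge. The position of this vertex has two degrees of freedom and enters at most one of the one-forms. The $L_\infty$ relations with one argument $b$ therefore reduce to
\[ [U_l(\pi_1,\dots,\pi_l),b]=\sum_iU_l(\pi_1,\dots,[\pi_i,b],\dots,\pi_l).\]
The bracket with $b$ acts on $\h_\gamma$ as the scalar $\gamma(b)$, so this is (\ref{divisor}).
\end{proof}

\begin{prop}\label{cohom}
If $\gamma\neq0$, then $U_1\colon\h_\gamma\to\g_\gamma$ is a quasi-isomorphism. Moreover, $H^j(\g_0)=0$ for $j\leq-2$.
\end{prop}
\begin{proof}
Let $\bar A=(\Lambda^{>0}V)[1]$. It lies in non-negative degrees, and its part of degree zero is $V$. Let $C$ be the reduced cyclic complex of $A$. It is spanned by the nonempty cyclic words in $\bar A$, and its differential raises the degree by one. The ring $\mathcal{S}=\Sym V$ acts on $C$ by chain maps, with $b\in V$ acting by insertion in all positions. Let $\R_\gamma$ be the quotient of $\mathcal{S}$ by the elements $b-\gamma(b)$.

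A cochain of degree $j$ in $\g_\gamma$ amounts to a linear form on $C^{n-2-j}\otimes_{\mathcal{S}}\R_\gamma$, together with the number $\langle\psi_0,1\rangle$. This number vanishes unless $j=n-1$. It also vanishes if $\gamma\neq0$, because $\gamma(b)\langle\psi_0,1\rangle=\pm\langle\psi_1(1),b\rangle=0$. So we must compute the cohomology of $C\otimes_{\mathcal{S}}\R_\gamma$.

The differential forms of $A$ are $\Omega=\Lambda V\otimes\mathcal{S}$, and their de Rham differential is the Koszul differential. Since $A$ is free graded-commutative, the map
\begin{equation}\label{HKR}
C\to\Omega/(d\Omega+\R),\qquad (v_0,\dots,v_k)\mapsto\frac{1}{k!}\,v_0\,dv_1\cdots dv_k,
\end{equation}
is a quasi-isomorphism to a complex with zero differential \cite[\S5.4]{Loday}. It is $\mathcal{S}$-linear, and its target lies in degrees at most $n-1$.

We next study the flatness of $C$. Let $\mathcal{T}=\bigoplus_{k\geq0}\bar A^{\otimes k}$, with the shuffle product. This is a connected Hopf algebra containing $\mathcal{S}$ as a Hopf subalgebra, so it is a free $\mathcal{S}$-module \cite{MM}. Let $\mathcal{T}^+$ be its augmentation ideal. The norm map and the map $1-(\text{rotation})$ give an exact sequence
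\[ 0\to C\to\mathcal{T}^+\to\bar A\otimes\mathcal{T}\to C\to0.\]
Here $\mathcal{S}$ acts on the second factor of $\bar A\otimes\mathcal{T}$. The outer maps are $\mathcal{S}$-linear by inspection. So is the middle one, because the two terms in which an inserted $b$ lands in the first factor cancel.

The module $\mathcal{T}^+$ coincides with $\mathcal{T}$ in positive degrees, and in all degrees after localizing at a point $\gamma\neq0$. In either situation, splicing copies of the sequence exhibits $C$ as an arbitrarily high syzygy in a free resolution. Since $\mathcal{S}$ has finite global dimension, $C^i$ is flat for $i>0$, and all of $C$ is flat at $\gamma\neq0$.

Let $\gamma\neq0$. The Koszul complex splits after localizing at $\gamma$, so the target of (\ref{HKR}) is flat there as well. Over a ring of finite global dimension, an acyclic complex of flat modules stays acyclic under any tensor product. Applying this to the cone of (\ref{HKR}), we find that
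\[ C\otimes_{\mathcal{S}}\R_\gamma\to\Lambda V/\iota_\gamma\Lambda V\]
is a quasi-isomorphism. Under the Poincar\'e pairing its transpose is $U_1\colon\h_\gamma\to\g_\gamma$, up to signs.

For $\gamma=0$, let $Z^n$ be the module of cocycles in $C^n$. By (\ref{HKR}), the map $C^{n-1}\to Z^n$ is onto and the sequence $0\to Z^n\to C^n\to C^{n+1}\to\cdots$ is exact. All its terms are flat, $Z^n$ being again a high syzygy. Hence $C\otimes_{\mathcal{S}}\R_0$ has no cohomology in degrees at least $n$. These degrees correspond to $j\leq-2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{potential}]
Choose $E$ larger than the $\omega'$-areas of the classes occurring in $W_{std}$, and of all classes $(0,e)$ with $e\in\N^\ell$ and $\nu(e)\leq N_0$.

A nonzero class $\beta=(0,e)$ in $\widehat G$ has $\mu(\beta)=2\nu(e)\geq4$. For such a class, neither $\h_0q^\beta$ nor $\g_0q^\beta$ has cohomology in degrees at most $2$. By proposition \ref{cohom}, the map $U_1$ is therefore an isomorphism on cohomology in degrees at most $2$, for each class $\beta$ separately. We now apply the Goldman--Millson theorem \cite{GM}, in its version for $L_\infty$ morphisms \cite[\S4]{Kontsevich}: such a morphism induces a bijection on gauge classes of Maurer--Cartan elements. (The proof adds one class $\beta$ at a time, in order of area, and uses no cohomology above degree $2$.) This applies to $U\colon\h(K)\to\g(K)$ for each of $K=G_0,G,\widehat G$.

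So $\mathfrak{m}^0$ and $\mathfrak{m}^1$ correspond to Maurer--Cartan elements $\pi^0\in\h(G_0)$ and $\pi^1\in\h(G)$. By theorem \ref{fukaya},
\begin{equation}\label{gauge}
\pi^1=\exp(\mathrm{ad}\,\eta)\,\pi^0
\end{equation}
for some $\eta\in\h(\widehat G)$ of degree zero.

An element of degree one has a $(2-\mu(\beta))$-vector as its component in the class $\beta$. Let $W^0$ and $W$ be the function parts of $\pi^0$ and $\pi^1$, where we write $z^\gamma t^e$ for $z^\gamma q^{(\gamma,e)}$. Then $W$ has property (1).

By proposition \ref{enlarge}, the classes of Maslov index $2$ in $G_0$ are those occurring in $W_{std}$, and they are indecomposable. In such a class, $\mathfrak{m}^0_\beta$ and $U_1(\pi^0_\beta)$ differ by a Hochschild coboundary, which has no component without inputs. Hence $W^0$ agrees with $W_{std}$ up to the signs of its terms. Changing the signs of some of the variables $z_i$ and $t_j$, we may assume that $W^0=W_{std}$.

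The components of $\eta$ are $p$-vectors with $p=1-\mu(\beta)$ odd. The bracket of a $p$-vector with a $p'$-vector is a $(p+p'-1)$-vector. So only the vector field part $v$ of $\eta$ affects functions, and (\ref{gauge}) gives
\[ W=\exp(v)\,W_{std}\]
in the monoid ring of $\widehat G$, modulo monomials of $\omega'$-area at least $E$.

A monomial of $W$ with $e=0$ is thus the product of some $z_i$ with monomials of $v$. The latter must also have $e=0$, and they have positive area. Hence $a\cdot\gamma\geq a_i\geq1$, which is property (2).

Finally, $v$ is a sum of fields $z^\gamma t^eb$ with $\gamma(b)=0$. Such a field sends $z^{\gamma'}t^{e'}$ to $\gamma'(b)z^{\gamma+\gamma'}t^{e+e'}$, which is zero if $\gamma+\gamma'=0$. So the ring automorphism $\exp(v)$ preserves constant terms, and $\ct(W^N)=\ct(W_{std}^N)$ modulo monomials of area at least $E$. Both sides involve only monomials $t^e$ with $\nu(e)=N$. By the choice of $E$, property (3) follows.
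\end{proof}

\section{The Exceptional Pairs}\label{except}
Theorem \ref{products} decides whether $T(a)\hookrightarrow X$ for every product of balls when $d\leq1$, and in particular for every polydisc. It also decides this for every $d$ when no factor of $X$ is two-dimensional.

For an exceptional pair with $n=2$ there is no embedding, by theorem \ref{HO}. For $n\geq3$ we have not settled the exceptional pairs. The proof of lemma \ref{sign} still controls the classes that meet the divisor of the large factor at most once, which are the analogues of the curves of degree one in the second factor used in \cite{Irvine}. However, proposition \ref{variables} requires all degrees in every factor.

\begin{thebibliography}{99}
\bibitem{Auroux} D. Auroux, \emph{Holomorphic discs of negative Maslov index and extended deformations in mirror symmetry}, arXiv:2309.13010.
\bibitem{Chekanov} Yu. Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. 223 (1996).
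\bibitem{CS} Yu. Chekanov and F. Schlenk, \emph{Lagrangian product tori in tame symplectic manifolds}, arXiv:1502.00180.
\bibitem{ChoOh} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).
\bibitem{CM} K. Cieliebak and K. Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018).
\bibitem{FL} S. Faisal and Y. Li, \emph{Lagrangian capacity and chain level string topology}, arXiv:2606.20051.
\bibitem{FS} G. Felder and B. Shoikhet, \emph{Deformation quantization with traces}, Lett. Math. Phys. 53 (2000).
\bibitem{Fukaya} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).
\bibitem{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).
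\bibitem{Guth} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. 172 (2008).
\bibitem{HKM} A. Harder and J. Kramer-Miller, \emph{The diagonal and Hadamard grade of hypergeometric functions}, arXiv:2504.10354.
\bibitem{HK} R. Hind and E. Kerman, \emph{New obstructions to symplectic embeddings}, Invent. Math. 196 (2014).
\bibitem{HKshape} R. Hind and E. Kerman, \emph{New constraints on Lagrangian embeddings and the shape invariant}, arXiv:2602.10291.
\bibitem{HO} R. Hind and E. Opshtein, \emph{Squeezing Lagrangian tori in dimension 4}, Comment. Math. Helv. 95 (2020).
\bibitem{HZ} R. Hind and J. Zhang, \emph{The shape invariant of symplectic ellipsoids}, Invent. Math. 236 (2024).
\bibitem{Irvine} D. Irvine, \emph{The stabilized symplectic embedding problem for polydiscs}, arXiv:1907.13159.
\bibitem{Katz} N. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).
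\bibitem{Kontsevich} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).
\bibitem{Loday} J.-L. Loday, \emph{Cyclic Homology}, Grundlehren Math. Wiss. 301, Springer.
\bibitem{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).
\bibitem{Seidel} P. Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. 20 (2011).
\bibitem{Tonkonog} D. Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.
\bibitem{Tu} J. Tu, \emph{On the reconstruction problem in mirror symmetry}, Adv. Math. 256 (2014).
\bibitem{WC} T. Willwacher and D. Calaque, \emph{Formality of cyclic cochains}, Adv. Math. 231 (2012); arXiv:0806.4095.
\bibitem{Yuan} H. Yuan, \emph{Family Floer program and non-archimedean SYZ mirror construction}, arXiv:2003.06106.
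\end{thebibliography}
\end{document}
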